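\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\ps}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\seq}{\subseteq}
\newcommand{\es}{\emptyset}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\oca}{\mathsf{OCA}_T}
\newcommand{\ars}{\mathsf{OCA}_{ARS}}
\newcommand{\pid}{\mathsf{PID}}
\newcommand{\cla}{\mathsf{CLA}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{assumption}[definition]{Assumption}

\begin{document}

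\title{Open Colorings Together with P-Ideals and a Large Continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We formulate a single Ramsey principle, the \emph{Clique Axiom}, which implies both Todor\v{c}evi\'c's Open Coloring Axiom and the P-ideal Dichotomy, with no restriction on the size of the objects involved. From a supercompact cardinal we prove that it is consistent with $\mathfrak p=\aleph_2$ and an arbitrarily large continuum. Thus the conjunction of these two dichotomies, unlike the conjunction of the two open coloring axioms, does not bound the continuum. We force with a restricted memory iteration whose side conditions, called \emph{schedules}, make coordinates with independent memories take turns.
\end{abstract}

\maketitle

\section{Introduction}

Although Ramsey's Theorem does not extend to uncountable sets, the Proper Forcing Axiom recovers versions of it for colorings with enough structure. Two such versions account for a large share of the applications of that axiom.

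\begin{definition}
The \emph{Todor\v{c}evi\'c Open Coloring Axiom} $\oca$ (\cite{T89}) asserts that an open graph on a set of reals is countably chromatic or has an uncountable clique.

An ideal $\mathcal I$ of countable subsets of $S$ which contains the finite sets is a \emph{P-ideal} if any countably many members of $\mathcal I$ are almost contained in a single member. A set is \emph{orthogonal} to $\mathcal I$ if it has no infinite subset in $\mathcal I$. The \emph{P-ideal Dichotomy} $\pid$ (\cite{AT}, \cite{T00}) asserts that for every P-ideal, either $S$ is a countable union of orthogonal sets or there is an uncountable $Y\seq S$ with $[Y]^{\om}\seq\mathcal I$.
\end{definition}

Both axioms constrain cardinal arithmetic. $\oca$ implies $\mathfrak b=\aleph_2$ (\cite{T89}), and $\pid$ implies $\mathfrak b\leq\aleph_2$ and the Singular Cardinal Hypothesis (\cite{T11}, \cite{Viale}). This led Todor\v{c}evi\'c to ask whether such dichotomies bound the continuum (see \cite{MooreICM}, \cite{T11}).

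The question has to be asked of the axioms \emph{jointly}. Gilton and Neeman \cite{GN} showed that the open coloring axiom $\ars$ of Abraham, Rubin and Shelah \cite{ARS} is consistent with $2^{\aleph_0}=\aleph_3$, and yet Moore \cite{Moore} had shown that $\oca+\ars$ implies $2^{\aleph_0}=\aleph_2$. So models for the individual axioms do not tell us what their conjunction does.

The closest results in the literature restrict the size of the instances. Farah obtained $\oca$ for spaces of size $\aleph_1$ with a large continuum (see \cite{GN}), and Neeman \cite{Neeman} extended this to spaces of size less than the continuum. Asper\'o and Golshani \cite{AG} combined a large continuum with many consequences of the Proper Forcing Axiom, among them $\oca$ for spaces of size $\aleph_1$ and $\pid$ for $\aleph_1$-generated ideals on $\om_1$. Their model also satisfies $\ars$, so the full $\oca$ fails there.

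We treat the unrestricted axioms together, by way of a common strengthening.

\begin{definition}\label{def:cla}
A \emph{clique problem} consists of a second countable space $\Omega$ (no separation axiom is assumed), a proper $\sigma$-ideal of \emph{null} subsets of $\Omega$ containing the singletons, and two relations $E,R\seq\Omega^2$ such that:
\begin{enumerate}
\item $E$ is open and symmetric, and $W^2\cap E\neq\es$ for every non-null $W$;
\item for every non-null $W$ there are a countable $A\seq W$ and a null $Z$ such that for each finite $F\seq\Omega\setminus Z$, some $x\in A$ satisfies $\{x\}\times F\seq R$.
\end{enumerate}
Write $x\lhd y$ if $\la x,y\ra\in E\cap R$. A \emph{solution} is a sequence $\la x_\alpha:\alpha<\om_1\ra$ of distinct points with $x_\alpha\lhd x_\beta$ for all $\alpha<\beta$. The \emph{Clique Axiom} $\cla$ asserts that every clique problem has a solution.
\end{definition}

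The two clauses abstract the two classical arguments of Todor\v{c}evi\'c's side condition method: the one for open graphs, and the one for P-ideals and ideal-based forcings (compare \cite{Zapletal}, \cite{CZ}). Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\ka$ be supercompact and let $\lambda>\ka$ sat\-is\-fy $\lambda^{<\lambda}=\lambda$. There is a forcing extension, preserving all cardinals from $\ka$ on, in which $\cla$ holds, $\mathfrak p=\aleph_2=\ka$, and $2^{\aleph_0}=2^{\aleph_1}=\lambda$.
\end{theorem}

\begin{corollary}\label{cor:main}
If a supercompact cardinal is consistent, then so is
$$\oca+\pid+\mathfrak p=\aleph_2+2^{\aleph_0}=\aleph_3.$$
The same holds with arbitrarily large values of the continuum.
\end{corollary}

By Moore's theorem, $\ars$ cannot be added to this list. In particular $\ars$ does not follow from $\oca+\pid+\mathfrak p=\aleph_2$. Our method does not give the full $\mathsf{MA}_{\aleph_1}$, and we do not know whether that axiom can be added.

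The proof is organized around one idea: coordinates which cannot see each other should take turns. As in \cite{GN}, we build a long forcing out of pieces with small memories. By supercompactness, each clique problem in the final model reflects to some memory, and we add a solution to the reflected problem by finite conditions. The difficulty is that the posets attached to two different memories can have a product which collapses $\om_1$. We therefore add each point during an interval of countable ordinals, in which the competing coordinates outside its memory must be idle. This lets us copy a condition into a countable model one point at a time, working at each step in the extension by a single memory.

Several ingredients are borrowed. Models as side conditions are due to Todor\v{c}evi\'c, and restricted memory to Shelah \cite{Shelah}. Our requirements on pairs of models are a variant of Krueger's adequate sets \cite{Krueger}, and our markers are suggested by those of Asper\'o and Mota \cite{AM}. The downward induction in Section \ref{sec:separate} descends from the one used for open colorings in \cite{ARS} and \cite{T89}.

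Section \ref{sec:prelim} derives $\oca$ and $\pid$ from $\cla$ and prepares the ground model. Section \ref{sec:schedules} defines the forcing and proves its chain condition. The next three sections show that $\om_1$ is preserved: Section \ref{sec:tools} provides two tools, Section \ref{sec:reflect} deals with the relation $R$, and Section \ref{sec:separate} deals with $E$. We prove Theorem \ref{thm:main} in Section \ref{sec:final}.

\section{Clique Problems and the Ground Model}\label{sec:prelim}

\subsection{Notation and Conventions}

Apart from a preliminary collapse, our posets consist of finite sets, ordered by reverse inclusion. We call countable ordinals \emph{times}, and write $\de_Q=Q\cap\om_1$ for a model $Q$. A \emph{reduction} of a condition $p$ to a subposet is a member of the subposet all of whose extensions there are compatible with $p$. Objects of the different kinds defined below are tacitly tagged so that they cannot be confused.

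\subsection{Basic Facts about Clique Problems}

\begin{proposition}\label{prop:implies}
$\cla$ implies $\oca$ and $\pid$.
\end{proposition}
\begin{proof}
If $E$ is an open graph which is not countably chromatic, declare the countably chromatic sets null and let $R$ hold everywhere.

Now let $\mathcal I$ be a P-ideal on $S$, where $S$ is not a countable union of orthogonal sets. Give $\Omega=S\times\mathcal I$ the indiscrete topology and let $E=\Omega^2$. Let $\la x,B\ra\mathrel{R}\la x',B'\ra$ mean that $x\in B'\setminus\{x'\}$. The null sets are the subsets of the sets
$$\{\la x,B\ra:x\in S_0\text{ or }A\not\seq^*B\},$$
where $A\in\mathcal I$ and $S_0$ is a countable union of orthogonal sets. They form a proper $\sigma$-ideal. The projection to $S$ of a non-null $W$ has an infinite subset $A_0\in\mathcal I$. A countable subset of $W$ projecting onto $A_0$, together with $Z=\{\la x,B\ra:A_0\not\seq^*B\}$, witnesses clause (2). The first coordinates of a solution form the required set $Y$.
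\end{proof}

In a clique problem, we say that a point $x$ \emph{faces} a set $U$ if $U\times\{x\}\seq E$.

\begin{lemma}\label{lem:null}
The following sets are null.
\begin{enumerate}
\item For $P\seq\Omega$, the set of $x\in P$ such that $\{y\in P:x\lhd y\}$ is null.
\item For a family $\cT$ of open sets, the set of $x$ such that $\cT$ contains a neighborhood base at $x$ but $x$ faces no member of $\cT$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose the set $W$ in (1) is non-null. Remove from it all basic open sets which meet it in a null set, and apply clause (1) of Definition \ref{def:cla}. This gives open $U,U'$ with $U\times U'\seq E$, both meeting $W$ in non-null sets. Take $A$ and $Z$ as in clause (2) for $W\cap U$. Every $y\in (W\cap U')\setminus Z$ satisfies $x\lhd y$ for some $x\in A$. So $W\cap U'$ is null, a contradiction.

If $x,y$ belong to the set in (2) and $\la x,y\ra\in E$, then $y$ faces a neighborhood of $x$ from $\cT$. So there is no such pair.
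\end{proof}

\subsection{Nodes and Memories}

Let $V_0$ satisfy the hypotheses of Theorem \ref{thm:main}. Fix an inaccessible $\iota<\ka$, let $g$ be generic for $\operatorname{Col}(\om,{<}\iota)$, and work from now on in $V=V_0[g]$. Let $H=H(\lambda)$ and fix a bijection $\phi:\lambda\to H$. Call $Y\seq H$ \emph{old} if $|Y|<\ka$ and $\phi^{-1}[Y]\in V_0$. Finite subsets of $H$ are old, and the old sets are closed under unions, intersections and differences of two sets. The collapse is there to give item (1) of the next lemma, in the same way that it produces Kurepa trees.

\begin{lemma}\label{lem:old}
\begin{enumerate}
\item If $b$ is countable, then so is $\{b\cap Y:Y\text{ old}\}$.
\item The countable old sets are stationary in $[H]^\om$.
\item There is $\ell:\ka\to V_\ka$ such that for every set $z$ and every $\theta\geq\lambda$ there is a $\theta$-supercompactness embedding $j:V\to V^*$, with critical point $\ka$, such that $j(\ell)(\ka)=z$ and $j[H]$ is old in the sense of $V^*$.
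\end{enumerate}
\end{lemma}
\begin{proof}
A countable set of ordinals is covered by some $b'\in V_0$ of size less than $\iota$ there, and $\mathcal P(b')\cap V_0$ is countable in $V$. This gives (1). For (2), cover a given function $[\lambda]^{<\om}\to\lambda$ by a function in $V_0$ whose values are sets of size less than $\iota$, and close off in $V_0$.

By Laver's theorem \cite{Laver}, $V_0$ has a function $\ell_0$ such that every set is $j_0(\ell_0)(\ka)$ for some $\theta$-supercompactness embedding $j_0$, for any large $\theta$. Let $\ell$ interpret the values of $\ell_0$ as names, using $g$. Choose $j_0$ for a name for $z$ and lift it to $V$. The set $j_0[\lambda]$ lies in the target model of $j_0$, so $j[H]$ is old.
\end{proof}

Let $\cH$ be $(H,\in,\phi,\ka,\ell)$ with a predicate for the old sets. It has definable Skolem functions.

\begin{definition}
A \emph{node} is a countable old $K\prec\cH$. A \emph{memory} is an old $\xi\prec\cH$ such that $\xi\cap\ka\in\ka$ and $[\xi]^{\om}\seq\xi$.
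\end{definition}

Any element of a memory which has size less than $\ka$ is a subset of that memory. The intersection of a node with a node or a memory is a node, so the nodes contained in a memory $\xi$ are stationary in $[\xi]^\om$. For $j$ as above, $j[H]$ is a memory in $V^*$. Hence any expansion of $\cH$ by finitely many predicates has an elementary submodel which is a memory. Finally, Lemma \ref{lem:old}(1) gives:
\begin{equation}\tag{K}
\text{if $K$ is a node, $b\in K$ is countable and $Y$ is old, then $b\cap Y\in K$.}
\end{equation}

\section{Schedules}\label{sec:schedules}

\subsection{Definition and Basic Facts}

The memories will be the coordinates of our iteration. Side conditions are built from four kinds of \emph{atoms}. In this list $h,h'$ are times and $a,s,o$ are countable old sets.
\begin{itemize}
\item A node $K$, of \emph{height} $\de_K$.
\item A \emph{marker} $\la h,a\ra$, of height $h$.
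\item A \emph{wall} $\la h,h',s,o\ra$ with $h\leq h'$, of height $h$.
\item A \emph{block} $\la\xi,h,h'\ra$, where $\xi$ is a memory and $h<h'$.
\end{itemize}
A set $c$ is \emph{closed under} the marker $\la h,a\ra$ if $a\cap\xi\seq c$ for every memory $\xi\in a\cap c$.

Let $p$ be a finite set of atoms and $\tau$ a time. We say $y$ is \emph{active} at $\tau$ if $y\in a$ for some marker $\la\tau,a\ra\in p$, or if $p$ has a block $\la y,h,h'\ra$ with $\tau\in\{h,h'\}$. It is \emph{busy} at $\tau$ if $p$ has a block $\la y,h,h'\ra$ with $h\leq\tau\leq h'$. For a marker $\la h,a\ra\in p$ and $\tau\geq h$, its \emph{thread} at $\tau$ is the closure of $a$ under the markers of $p$ of height at most $\tau$.

The \emph{record} of $p$ at $\la y,\tau\ra$ specifies whether $y$ is active at $\tau$, whether it is busy at $\tau$, and, if $y$ is a memory, the set $\bigcup\{a\cap y:\la\tau,a\ra\in p,\ y\in a\}$. Threads can be computed from records, and the records of a union are determined by those of its parts.

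\begin{definition}
A \emph{schedule} is a finite set of atoms satisfying the following.
\begin{enumerate}
\item[(S1)] Let $K,N$ be nodes in it with $\de_K\leq\de_N$. Then $K\cap\alpha\seq N$ for all $\alpha\in K\cap N\cap\ka$, and $b\cap N\in N$ for all countable $b\in K$. If $\de_K<\de_N$, then $K\cap N\in N$.
\item[(S2)] Each node $N$ in it is closed under its markers of height less than $\de_N$. Also $b\cap N\in N$ whenever $b$ is one of the sets $a,s,o$ of a marker or wall of height less than $\de_N$.
\item[(S3)] For each wall $\la h,h',s,o\ra$, the set $s$ is closed under the markers of height at most $h$, and no member of $o$ is active at a time in $(h,h']$.
\item[(S4)] If $\xi$ and $y$ lie in the same thread at $\tau$, with $\xi$ busy and $y$ active at $\tau$, then $y\in\xi\cup\{\xi\}$.
\end{enumerate}
\end{definition}

Clause (S4) is the requirement that coordinates take turns. Subsets of schedules are schedules. In (S1) we also have $K\cap B\seq N$ for each $B\in K\cap N$ of size less than $\ka$, since both models contain the $\phi$-least enumeration of $B$.

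We say $p$ is \emph{marked at} a node $N$ if it contains both $N$ and the marker $\la\de_N,N\ra$. Any schedule in $N$ remains a schedule when these two atoms are added. A \emph{cut} of $p$ is a node at which $p$ is marked, or an arbitrary memory.

\begin{definition}
Let $Q$ be a node or a memory. The \emph{trace} $p|Q$ consists of the blocks in $p\cap Q$ together with the following atoms, one for each node, marker and wall of $p$ of height less than $\de_Q$:
\begin{itemize}
\item $K\cap Q$ for a node $K$, and $\la h,a\cap Q\ra$ for a marker $\la h,a\ra$;
\item $\la h,h',s\cap Q,o\cap Q\ra$ for a wall $\la h,h',s,o\ra$ with $h'<\de_Q$, and $\la h,h,s\cap Q,\es\ra$ for one with $h'\geq\de_Q$.
\end{itemize}
\end{definition}

Traces commute with unions, $p\cap Q\seq p|Q$, and $(p|Q)|Q'=p|Q'$ when $Q'\seq Q$.

\begin{lemma}\label{lem:trace}
Let $Q$ be a cut of a schedule $p$.
\begin{enumerate}
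\item If $Q$ is a node, then no member of $Q$ is busy at $\de_Q$.
\item $p|Q$ belongs to $Q$ and has the same records as $p$ on $Q\times\de_Q$, and $p\cup p|Q$ is a schedule.
\item If $t\in Q$ is a schedule containing $p|Q$, then $p\cup t$ satisfies \textup{(S1)--(S3)}. Its records are those of $t$ on $Q\times\de_Q$ and those of $p$ elsewhere.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\xi\in Q$ were busy at $\de_Q$, then the active set $\{\xi\}\in Q$ would violate (S4). This proves (1). In particular, a block at a memory in $Q$ which starts before $\de_Q$ belongs to $Q$.

Call a node, marker or wall \emph{low} if its height is less than $\de_Q$. For either kind of cut, using (K), we have:
\begin{enumerate}
\item[$(*)$] $Q$ is closed under the low markers of $p$, and the trace of each low atom is in $Q$. For a low node $K$, we have $K\cap\alpha\seq Q$ for $\alpha\in K\cap Q\cap\ka$, and $b\cap Q\in K\cap Q$ for countable $b\in K$.
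\end{enumerate}
The first two assertions of (2) follow. Consider an instance of (S1) or (S2) in $p$. If we replace the atom other than $N$ by its trace, the required inclusions become weaker and the required memberships follow from (K). If we replace $N$ by its trace, then both atoms are low and the requirement follows from $(*)$. The same reasoning gives (S3). Adding traces changes no record, and each new thread is contained in a thread of $p$, so (S4) persists.

For (3), note that the nodes of $t$ and the sets in its markers and walls are subsets of $Q$. So by $(*)$, a requirement relating an atom of $t$ to a block or low atom of $p$ follows from the same requirement for the trace, which is in $t$. For example, if $K\in p$ and $N\in t$ are nodes with $\de_K\leq\de_N$, and $b\in K$ is countable, then $b\cap Q\in K\cap Q$ and so $b\cap N=(b\cap Q)\cap N\in N$. The only information lost in the trace is the set $o$ of a wall with $h<\de_Q\leq h'$, and such an $o$ is disjoint from $Q$ by (S3).

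Atoms of height at least $\de_Q$ occur only if $Q$ is a node. For a node $N$ of such height, the requirements relating $N$ to $t$ follow from (S1) for $Q$ and $N$, since the nodes and sets occurring in $t$ are countable elements of $Q$. The set $s$ of a wall of such height is closed under $\la\de_Q,Q\ra$, and so under all markers of $t$. The assertion about records follows from (2).
\end{proof}

\subsection{Scheduled Iterations}

\begin{definition}
A memory $\xi$ is \emph{regular} if for every schedule $p$ and every node $M\in\xi$ there is a schedule $\bar p\in\xi$ such that $p|\xi\seq\bar p$, $\bar p|M=p|M$, and $p\cup r$ is a schedule for every schedule $r\in\xi$ containing $\bar p$.
\end{definition}

We define posets $\ps_\zeta\seq\zeta$ by $\in$-recursion on memories $\zeta$, and finally for $\zeta=H$. Suppose $\ps_\xi$ is defined, and let $c$ be the transitive collapse of $\xi$. Call $\xi$ \emph{live} if it is regular and $\ell(\xi\cap\ka)$ is a pair consisting of an infinite ordinal $\mu_\xi$ and a $c[\ps_\xi]$-name for the following data:
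\begin{itemize}
\item a clique problem on $\mu_\xi$, with an enumerated base $\la U^\xi_n:n<\om\ra$;
\item a proper filter $\mathcal F_\xi$ on $\om$ containing the cofinite sets.
\end{itemize}
Using $c$, we regard these data as named in $\ps_\xi$. Set
$$D_\xi=\mathcal P(\mu_\xi\times\xi)\cup\mathcal P(\xi)\cup\mu_\xi\cup\xi,\qquad\theta_\xi=\beth_\om(|\mu_\xi\times\xi|).$$
Both are definable from $\xi$ in $\cH$, and $|D_\xi|<\theta_\xi<\ka$. The set $D_\xi$ contains $\ps_\xi$ and all nice $\ps_\xi$-names for subsets of $\mu_\xi$.

There are three kinds of \emph{entries} with \emph{coordinate} $\xi$, or \emph{at} $\xi$, for live $\xi$.
\begin{itemize}
\item An \emph{event} $e=\la\xi,\de^-,\de^+,x\ra$, where $\de^-<\de^+<\om_1$ and $x<\mu_\xi$. It \emph{starts} at $\de^-$, \emph{ends} at $\de^+$, and has \emph{interval} $[\de^-,\de^+]$ and \emph{point} $x_e=x$.
\item A \emph{digit} $\la\xi,n\ra$, where $n<\om$.
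\item A \emph{pledge} $\la\xi,m,\dot B\ra$, where $m<\om$ and $\dot B$ is a nice $\ps_\xi$-name for a member of $\mathcal F_\xi$.
\end{itemize}
The events will build a solution, and the digits a pseudo-intersection of $\mathcal F_\xi$.

A set $p$ \emph{certifies} a statement at $\xi$ if there are finitely many members of $\ps_\xi$, each a subset of $p$, such that the statement holds in $V[G_\xi]$ for every $\ps_\xi$-generic $G_\xi$ containing them. These members of $\ps_\xi$ are the \emph{certificates}.

\begin{definition}
$\ps_\zeta$ consists of the finite sets $p\seq\zeta$ of atoms and entries such that:
\begin{enumerate}
\item[(C1)] The atoms of $p$ form a schedule.
\item[(C2)] Let $e=\la\xi,\de^-,\de^+,x\ra\in p$ be an event. Then $p$ contains the block $\la\xi,\de^-,\de^+\ra$, nodes $K^-,K^+$ of heights $\de^-,\de^+$, and the two markers $\la\de^\pm,(K^\pm\cap\xi)\cup\{\xi\}\ra$. Both nodes contain $\xi$ and $\ps_\xi$, and $x\in K^+$. Moreover $p$ certifies at $\xi$ that $x$ lies in no null set belonging to $K^-[G_\xi]$.
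\item[(C3)] Distinct events $e,f\in p$ at the same $\xi$ have disjoint intervals. If $e$ is the earlier, then $p$ certifies $x_e\lhd x_f$ at $\xi$.
\item[(C4)] If $\la\xi,n\ra$ and $\la\xi,m,\dot B\ra$ are in $p$ and $n\geq m$, then $p$ certifies $n\in\dot B$ at $\xi$.
\end{enumerate}
We write $\ps=\ps_H$, so that $\ps_\xi=\ps\cap\xi$.
\end{definition}

We write $K^\pm_e$ for nodes as in (C2), and $M^\pm_e=K^\pm_e\cap\xi$. By (S1), the sets $K^\pm_e\cap D_\xi$ and $M^\pm_e$ do not depend on which nodes we use.

The terminology for schedules applies to conditions through their atoms, except that $p|Q$ now also includes the entries in $p\cap Q$. An entry belongs to a memory exactly when its coordinate does. Suppose $p$ is marked at $N$. An event of $p$ is \emph{$N$-high} if its coordinate is in $N$ and it starts after $\de_N$. By (S1) and Lemma \ref{lem:trace}(1), every event of $p$ with coordinate in $N$ is either $N$-high or an element of $N$.

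\subsection{Memories as Complete Subposets}

Let $p^\xi$ be the result of deleting from $p$ the entries which are not in $\xi$, keeping all atoms. This is a condition if $p$ is.

\begin{lemma}\label{lem:complete}
Let $p\in\ps$ and let $\xi$ be a memory.
\begin{enumerate}
\item $p\cup p|Q\in\ps$ for each cut $Q$ of $p$, and $p|\xi\in\ps_\xi$.
\item If $p|\xi\seq r\in\ps_\xi$ and the atoms of $p\cup r$ form a schedule, then $p\cup r\in\ps$.
\item $p$ and $p^\xi$ are compatible with the same members of $\ps_\xi$.
\item If $\xi$ is regular, then $\ps_\xi$ is a complete subposet of $\ps$. Moreover, for each node $M\in\xi$, $p$ has a reduction $\bar p\supseteq p|\xi$ to $\ps_\xi$ which has the same entries as $p|\xi$ and satisfies $\bar p|M=p|M$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), use Lemma \ref{lem:trace}. If $\eta\in\xi$ is live then $D_\eta\seq\xi$, so the nodes $K^\pm_e\cap\xi$ witness (C2) in $p|\xi$, and all certificates at $\eta$ survive. In (2), the entries at any one coordinate all lie in $r$ or all lie in $p$.

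If $r'$ extends both $p^\xi$ and $r\in\ps_\xi$, then $p\cup r'|\xi$ is a condition by (1) and (2), and it extends $r$. This gives (3). For (4), part (1) shows that compatibility is the same in $\ps_\xi$ and $\ps$. Apply regularity to the atoms of $p$ and add the entries of $p|\xi$. The result is a reduction by (2).
\end{proof}

If $G\seq\ps$ is generic and $\xi$ is live, we write $G_\xi=G\cap\xi$. We will use the following consequences without comment. If $p\in G$, then $p\cup p|Q\in G$ for each cut $Q$. If also $p|\xi\seq r\in G_\xi$, then $p\cup r\in G$. If $e\in p$ is an event at $\xi$, then $p|\xi$ is marked at $M^-_e$ and $M^+_e$.

\begin{lemma}\label{lem:cc}
$\ps$ and the poset of schedules are $\ka$-c.c.
\end{lemma}
\begin{proof}
The same argument works for both. Let $A$ be an antichain. Take a memory $Q$ which is elementary in $\cH$ expanded by $A$ and the set of memories. Suppose $q\in A\setminus Q$. By elementarity, $Q$ contains some $\bar q\in A$ and a memory $\bar Q$ with $\bar q|\bar Q=q|Q$. Let $t=\bar q\cup\bar q|\bar Q$.

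By Lemma \ref{lem:trace}, $q\cup t$ satisfies (S1)--(S3). Its records are those of $t$ on $Q$, and those of $q$ on $\bar Q\cup(H\setminus Q)$. The threads of $t$ lie in the first of these sets and the threads of $q$ in the second. So neither the threads nor their records change in the union, and (S4) holds. By Lemma \ref{lem:complete}(2), $q$ and $\bar q$ are compatible, a contradiction. Hence $A\seq Q$.
\end{proof}

\begin{lemma}\label{lem:regular}
If $j$ is as in Lemma \ref{lem:old}(3), then $\xi=j[H]$ is a regular memory in $V^*$, and $j(\ps)\cap\xi=j[\ps]$.
\end{lemma}
\begin{proof}
Only regularity needs proof. Let $p$ be a schedule of $V^*$ and $j(M)\in\xi$ a node. Write $p|\xi=j(a)$ and $p|j(M)=j(b)$. Let $B$ be the set of schedules $r$ such that $j(r)$ is incompatible with $p$, and let $A$ be maximal among the antichains contained in $B$. Then $j(A)=j[A]$ by Lemma \ref{lem:cc}.

The schedule $p\cup p|\xi$ contains $j(a)$, has trace $j(b)$ on $j(M)$, and is incompatible with all members of $j(A)$. By elementarity, some schedule $p_0\supseteq a$ with $p_0|M=b$ is incompatible with all members of $A$. No extension of $p_0$ is in $B$, so $\bar p=j(p_0)$ is as required.
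\end{proof}

\section{Simplifying the Task: Frames and the Exchange Game}\label{sec:tools}

Fix a large regular $\chi$. A \emph{hull} is a countable $X\prec H(\chi)$ with $\cH\in X$. The following proposition is the core of the paper, and its proof ends in Section \ref{sec:separate}.

\begin{proposition}\label{prop:generic}
Let $\zeta$ be $H$ or a live memory, let $T\seq\ps_\zeta$ be dense and open, and let $X$ be a hull containing $\zeta$ and $T$. Then every $q\in\ps_\zeta$ which is marked at $X\cap\zeta$ is compatible with a member of $T\cap X$.
\end{proposition}

We argue by $\in$-induction, so until the end of Section \ref{sec:separate} we make the following assumption.

\begin{assumption}\label{ass}
$\zeta$ is fixed, and Proposition \ref{prop:generic} holds for each live $\xi\in\zeta$.
\end{assumption}

For such $\xi$ and each dense open $T\seq\ps_\xi$, there is then a club of $M\in[\xi]^\om$ such that every member of $\ps_\xi$ marked at $M$ is compatible with a member of $T\cap M$. This can be expressed in $H$. Consequently, if a countable $K\prec\cH$ contains $\xi$ and $\ps_\xi$, then every member of $\ps_\xi$ marked at $K\cap\xi$ is $(K,\ps_\xi)$-generic.

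Our inner inductions will replace one event by finitely many events inside its memory. To measure this, let the \emph{weight} of a finite set of events be the natural sum of the ordinals $\om^{\operatorname{rank}(\xi)}$, with one term for each event, where $\xi$ is its coordinate. Such a replacement lowers the weight.

\subsection{Frames}

As we move through the events of a condition, we need the parameters collected so far to be available to the nodes of later events.

\begin{definition}
A \emph{frame} for $t\in\ps_\zeta$ is a triple $(X,\Lambda,h)$, where $X$ is a hull containing $\zeta$, $h$ is a time, and $\Lambda\seq X\cap\zeta$, such that:
\begin{enumerate}
\item[(F1)] $\Lambda$ is contained in a thread of $t$ at $h$;
\item[(F2)] if $\eta\in\Lambda$ is live, and $K\ni\eta$ is a node of height at least $h$ with $t\cup\{K\}\in\ps$, then $X\cap\theta_\eta\seq K$.
\end{enumerate}
\end{definition}

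This depends only on the atoms of $t$, and persists to extensions of $t$. By (S1), if $t$ is marked at $N=X\cap\zeta$, then $(X,N,\de_N)$ is a frame.

\begin{lemma}\label{lem:frame}
Let $(X,\Lambda,h)$ be a frame for $t$, and let $e=\la\xi,\de^-,\de^+,x\ra$ be an event of $t$ with $\xi\in\Lambda$ and $\de^-\geq h$.
\begin{enumerate}
\item $X\cap D_\xi\seq K^-_e\cap K^+_e$. In particular $\Lambda\cap\xi\seq M^-_e\seq M^+_e$.
\item If another event of $t$, with coordinate $\eta\in\Lambda$, starts in the interval of $e$, then $\eta\in\xi$.
\item There is a frame $(X',\Lambda\cup M_e^+,\de^++1)$ for $t$ with $X\cup\{x\}\seq X'$ and $X'\cap\xi=M^+_e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (1) follows from (F2), and (2) from (F1), (S4) and (C3).

For (3), let $\nu=|\mu_\xi\times\xi|$, and let $X'$ consist of the values $f(\alpha)$, where $f\in X$ is a function on $\nu$ and $\alpha\in K_e^+\cap\nu$. This is a hull which includes $X$, $\{x\}$ and $M_e^+$. The marker of $e$ at $\de^+$ gives (F1). We use the following observation.
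\begin{enumerate}
\item[$(**)$] Let $K$ be a node and $\theta\in X$ a strong limit of cofinality $\om$ with $\nu<\theta<\ka$. If $X\cap\theta\seq K$ and $K^+_e\cap\nu\seq K$, then $X'\cap\theta\seq K$.
\end{enumerate}
Indeed, if $f(\alpha)<\theta$, we may assume that $f$ maps into some $\beta\in X\cap\theta$. The set ${}^\nu\beta$ is in $X\cap K$ and has size less than $\theta$, so $f\in K$.

Taking $K=K_e^+$ gives $X'\cap\theta_\xi\seq K^+_e$, and hence $X'\cap\xi=M^+_e$. Now let $\eta$ and $K$ be as in (F2) for the new triple. If $\theta_\eta\leq\theta_\xi$, then $\theta_\eta\in K^+_e\cap K$, so $X'\cap\theta_\eta\seq K^+_e\cap\theta_\eta\seq K$. If $\theta_\eta>\theta_\xi$, then $\eta\notin\xi$, so $\eta\in\Lambda$ and $X\cap\theta_\eta\seq K$. In particular $\nu\in K$, so $K_e^+\cap\nu\seq K$ and $(**)$ applies.
\end{proof}

\subsection{The Exchange Game}

A \emph{type} is a finite set $\Sigma\seq H\times\om$. We call $\eta$ the coordinate of the pair $\la\eta,n\ra$. Let $f$ be an event at $\eta$ in a condition $r$.
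\begin{itemize}
\item $f$ is \emph{covered} by $\Sigma$ if $r$ certifies $x_f\in U^\eta_n$ for some $\la\eta,n\ra\in\Sigma$.
\item $f$ \emph{faces} $\Sigma$ if $r$ certifies that $x_f$ faces $U^\eta_n$ for every $\la\eta,n\ra\in\Sigma$.
\end{itemize}

We will need to extend two conditions inside a memory so that they acquire the same trace, while one type covers the high events of the first and is faced by the high events of the second. Each extension of one calls for a further extension of the other. The following game organizes this exchange.

Let $\xi\in\zeta$ be live and $\cR\seq\xi$ a set in $V$. The \emph{level} of an entry, or of a pair in a type, is the rank of its coordinate. Atoms have level $0$. The game $\cG(\cR)$ is played in $V[G_\xi]$. Set $\beta_{-1}=\operatorname{rank}(\xi)$. Round $i$ goes as follows.
\begin{enumerate}
\item I and then II name ordinals below $\beta_{i-1}$. The larger is $\beta_i$.
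\item II plays finite sets $u_i,F_i\seq\bigcup G_\xi$ of objects of level $\beta_i$, where $F_i$ consists of events.
\item I plays a finite $u_i'\seq\bigcup G_\xi$ and a type $\Sigma_i\in\xi$, both consisting of objects of level $\beta_i$. For each $f\in F_i$, at $\eta$ say, $x_f$ must face $U^\eta_n$ whenever $\la\eta,n\ra\in\Sigma_i$.
\end{enumerate}
The game ends after the round with $\beta_i=0$. Player I wins if the pair $\la\bigcup_i(u_i\cup u_i'),\bigcup_i\Sigma_i\ra$ is in $\cR$. All plays are finite, so the game is determined.

\begin{lemma}\label{lem:game}
Let $K\prec\cH$ be countable and contain $\xi$, $\ps_\xi$ and $\cR$. Let $r_0\in G_\xi$ be marked at $M=K\cap\xi$. Below, $r$ ranges over extensions of $r_0$ in $G_\xi$, and $\Sigma$ over types in $M$.
\begin{enumerate}
\item Suppose that $\la r|M,\Sigma\ra\in\cR$ whenever, in $r$, the $M$-high events are covered by $\Sigma$ and the events belonging to $M$ face $\Sigma$. Then I has a winning strategy in $\cG(\cR)$.
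\item If I has a winning strategy in $\cG(\cR)$, then there are $r$ and $\Sigma$ such that $\la r|M,\Sigma\ra\in\cR$ and the $M$-high events of $r$ face $\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Assumption \ref{ass}, $K[G_\xi]\cap V=K$. So a strategy in $K[G_\xi]$ answers moves from $M$ by moves from $M$.

We first describe how to extend a condition. Let $r\in G_\xi$, let $u\seq\bigcup G_\xi$ be a finite set of entries of level $\beta$, and consider finitely many true statements about extensions $V[G_\eta]$, for live $\eta\in\xi$ of rank $\beta$. Take a member of $G_\xi$ which contains $r\cup u$ and certifies these statements. Delete from it all entries of level at least $\beta$ which are not in $r\cup u$. The result is a condition, since the certificates at levels up to $\beta$ are intact and the entries at higher levels all come from $r$. It is in $G_\xi$, it certifies the statements, and its entries outside $r\cup u$ have level less than $\beta$.

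In each part, one player will maintain a condition $r\in G_\xi$, starting with $r_0$. In round $i$ she names the largest level below $\beta_{i-1}$ of an entry of $r$ with coordinate in $M$, or $0$ if there is none. She plays the members of $r|M$ of level $\beta_i$ as her set $u_i$ or $u_i'$. She then adds the other player's set to $r$ as above; in the last round this just means adding atoms. Later rounds add no entries of level $\beta_i$ or more. So the first component of the outcome is $r|M$ for her final $r$, and the level of every $M$-high event of this $r$ has been visited.

(1) Otherwise II has a winning strategy in $K[G_\xi]$. Let I play against it as described. In round $i$, the $M$-high events of $r$ of level $\beta_i$ are not in $M$, so they differ from the events in $F_i\cup u_i\cup u_i'$. Distinct events of $\bigcup G_\xi$ at the same coordinate have $E$-related points. Since $E$ is open, I can choose $\Sigma_i\in M$ to name a basic neighborhood of each of these high points which is faced by all the points of $F_i\cup u_i\cup u_i'$ at its coordinate. She certifies these facts when she extends $r$. The outcome is in $\cR$, a contradiction.

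(2) Let II play as described against a winning strategy in $K[G_\xi]$. In round $i$, let $F$ be the set of $M$-high events of $r$ of level $\beta_i$, and let $c\in M$ be the set of their coordinates. Consider the type with which the strategy would answer $u_i,F$, and let $\Sigma^*\in M$ be its restriction to the coordinates in $c$. By elementarity there is a legal $F_i\in M$ such that the answer to $u_i,F_i$ has the same restriction. II plays this $F_i$, and certifies that the events in $F$ face $\Sigma^*$. Her final $r$ and the resulting type are as required.
\end{proof}

\section{Reflecting Conditions}\label{sec:reflect}

In this section we treat the relations $R$, assuming that a type has already taken care of the relations $E$. The result is Corollary \ref{cor:reflect}.

\subsection{Roots and Opponents}

A \emph{guard} is a wall of the form $\la\ga,\ga,s,\es\ra$, which we write as $[\ga,s]$. A guard $w$ \emph{can be added} to $u$ if the atoms of $u\cup\{w\}$ form a schedule.

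Suppose $q$ is marked at $N$. A marker $\la h,a\ra\in q$ is \emph{sealed at $N$} by $[\ga,s]$ if $h\leq\ga<\de_N$ and $q$ contains a wall $\la\ga,h',S,S\setminus N\ra$ with $h'\geq\de_N$, $a\seq S$ and $S\cap N=s$. Sealing keeps the part of a thread which lies outside $N$ from interfering with the part inside. We can always arrange it by passing to a smaller node.

\begin{lemma}\label{lem:seal}
Let $q\in\ps$ be marked at $N$, and let $Q$ be $H$ or a memory. There is a guard $w=[\ga,s]\in N\cap Q$ which can be added to $q|N$, such that $s$ contains every coordinate in $N\cap Q$ of an entry of $q$, and such that the following holds. For every node $N_1\in N$ containing $q|N$ and $w$, some extension $q_1$ of $q$ by atoms is marked at $N_1$ and satisfies:
\begin{enumerate}
\item $q_1|N_1=q|N\cup\{w\}$;
\item the markers of $q_1$ of height below $\de_{N_1}$ are those of $q$ of height below $\de_N$;
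\item among them, those in $Q$ are sealed at $N_1$ by $w$, and those sealed at $N$ are sealed at $N_1$ by the same guard.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\ga<\de_N$ bound all heights and endpoints below $\de_N$ of atoms of $q$. Take the union of the sets $a$ of the markers of height at most $\ga$, add the coordinates in $N$ of the entries of $q$, and intersect with $Q$. Call the result $S$, and let $s=S\cap N$. The set $S$ is old and is closed under those markers. By (S2) and (K), both $S\cap K$ and $(S\setminus N)\cap K$ belong to $K$ for every node $K\in q$ of height above $\ga$. The assertions about $w$ follow.

Given $N_1$, add $N_1$ and $\la\de_{N_1},N_1\ra$ to $q$. Lemma \ref{lem:trace}(3) gives (S1)--(S3). From time $\de_N$ on, every thread is contained in a thread of $q$, because closure under $\la\de_N,N\ra$ implies closure under the new marker. In the interval $(\ga,\de_N)$, only members of $N_1$ are active, and anything busy is still busy at $\de_N$. So a failure of (S4) there would give one at $\de_N$. Finally add the wall $\la\ga,\de_{N_1},S,S\setminus N\ra$. It satisfies (S2) and (S3) by the first paragraph. Items (1)--(3) hold because $q|N$ and $s$ belong to $N_1$.
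\end{proof}

\begin{definition}
A \emph{root} is a tuple $\rho=(p,\Gamma,v,\Sigma)\in\zeta$. Here $p$ is a finite set of atoms and entries, $\Gamma\seq p$ is a set of guards, $v$ is a finite set of pairs $\la\xi,x\ra$ with $\xi$ live and $x<\mu_\xi$, and $\Sigma$ is a type. A coordinate is \emph{guarded} if it lies in $s$ for some $[\ga,s]\in\Gamma$.

A condition $t$ \emph{respects} $\rho$ if $p\seq t$ and each $w\in\Gamma$ has a \emph{witness}: a node $M\ni w$, at which $t$ is marked, such that $t$ and $p$ have the same records on $M\times\de_M$.

A condition $q\in\ps$ is an \emph{opponent} for $\rho$ at $N$ if $q$ is marked at $N$, $\rho\in N$, and:
\begin{enumerate}
\item[(O1)] $q|N=p$;
\item[(O2)] each marker of $q$ of height below $\de_N$ is sealed at $N$ by a member of $\Gamma$;
\item[(O3)] each coordinate in $N$ of an entry of $q$ is guarded;
\item[(O4)] each $N$-high event $f$ of $q$, at $\xi$ say, faces $\Sigma$, and $q$ certifies $x\mathrel{R}x_f$ whenever $\la\xi,x\ra\in v$.
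\end{enumerate}
\end{definition}

Thus $v$ lists the points which have already been checked against the opponent.

\begin{lemma}\label{lem:amalg}
Let $q$ be an opponent for $\rho$ at $N$, and let $t\in\ps\cap N$ respect $\rho$. Suppose that at each guarded coordinate $\xi$, all digits of $t$ are in $p$, and each event $e\in t\setminus p$ is covered by $\Sigma$ and has $\la\xi,x_e\ra\in v$. Then $q\cup t\in\ps$.
\end{lemma}
\begin{proof}
Lemma \ref{lem:trace}(3) gives (S1)--(S3) and describes the records of $q\cup t$. For (S4), let $c$ be the thread in $q\cup t$ of a marker $m$ at a time $\tau$.

Suppose $\tau\geq\de_N$. A set closed under $\la\de_N,N\ra$ is closed under the markers of $t$. So $c$ is contained in the thread in $q$ of either $m$ or $\la\de_N,N\ra$, and (S4) for $q$ applies. If $\tau<\de_N$ and $m\in t$, then $c$ is a thread of $t$ and (S4) for $t$ applies.

So suppose $\tau<\de_N$ and $m\in q$. Let $[\ga,s]\in\Gamma$ and $S$ seal $m$, let $M$ be a witness for this guard, and set $O=S\setminus N$. Then $S\seq O\cup M$. No member of $O$ is active in $(\ga,\de_N]$, and $S$ is closed under the markers of $q\cup t$ of height at most $\ga$. So, in forming $c$, a member of $O$ can only bring in members of $S$.

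If $\tau<\de_M$, then $c\seq O\cup M$ by (S2). On this set, up to time $\tau$, the records of $q\cup t$ are those of $q$, because $t$, $p$ and $q$ agree on $M\times\de_M$. So $c$ is a thread of $q$ and (S4) for $q$ applies.

If $\tau\geq\de_M$, then $c\setminus O$ is contained in the thread of $\la\de_M,M\ra$ in $t$. Let $\xi\in c$ be busy and $y\in c$ active at $\tau$. Then $y\notin O$, so $y\in N$. If $\xi\notin O$, we use (S4) for $t$. If $\xi\in O$, then its block cannot end in $(\ga,\de_N]$. So $\xi$ is busy and $y$ is active at $\de_N$, and we use the case $\tau=\de_N$.

It remains to check (C3) and (C4) at a coordinate where both $q$ and $t$ have entries. Such a coordinate is guarded, so the two conditions have the same digits there, which gives (C4). The events of $q$ there which are not $N$-high lie in $p\seq t$, and the events of $p$ lie in $q$. So the only new pairs consist of some $e\in t\setminus p$ and an $N$-high $f\in q$. For these, (O4) and the hypothesis on $e$ together certify $x_e\lhd x_f$.
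\end{proof}

\subsection{The Reflection Lemma}

Say that $T\seq\ps_\zeta$ \emph{absorbs} a root $\rho$ if for club many $N\in[\zeta]^\om$, every opponent for $\rho$ at $N$ is compatible with a member of $T\cap N$.

Note that if $X$ is a hull containing $\zeta$, $T$ and $\rho$, and $T$ absorbs $\rho$, then $X\cap\zeta$ contains nodes $N_1$ from such a club. These can be chosen to contain any given finitely many elements of $X\cap\zeta$.

\begin{lemma}[Reflection Lemma]\label{lem:reflect}
Let $T\seq\ps_\zeta$ be open, let $t\in T$, and let $(X,\Lambda,h)$ be a frame for $t$. Let $\rho=(p,\Gamma,v,\Sigma)$ be a root, with $T,\rho\in X$. Suppose that:
\begin{enumerate}
\item[(a)] $t$ respects $\rho$, with witnesses which are subsets of $\Lambda$ of height at most $h$;
\item[(b)] at each $\eta\in\Lambda$, all digits of $t$ are in $p$, each event $f\in t\setminus p$ is covered by $\Sigma$, and $\la\eta,x_f\ra\in v$ for each such $f$ which starts before $h$.
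\end{enumerate}
Then $T$ absorbs $\rho$.
\end{lemma}
\begin{proof}
We use induction on the weight of the set of events of $t$ which start at or after $h$, for all choices of the other data at once. Guarded coordinates lie in $\Lambda$ by (a). So if none of these events has its coordinate in $\Lambda$, then Lemma \ref{lem:amalg} applies at every $N$ containing $t$, and we are done.

Otherwise let $e=\la\xi,\de^-,\de^+,x_e\ra$ be the first to start among those with coordinate in $\Lambda$. For $x<\mu_\xi$ and $u,\Sigma',w\in\xi$, set
$$\rho[x,u,\Sigma',w]=\bigl(p\cup u\cup\{w\},\ \Gamma\cup\{w\},\ (v\setminus\xi)\cup\{\la\xi,x\ra\},\ (\Sigma\setminus\xi)\cup\Sigma'\bigr).$$
Let $\mathcal B$ be the set of $\la x,\la u,\Sigma',w\ra\ra$ such that $w$ is a guard which can be added to $u$, and $\rho[x,u,\Sigma',w]$ is a root which $T$ does not absorb. Then $\mathcal B\in X\cap D_\xi$, so $\mathcal B\in K_e^-\cap K_e^+$. Let $\cR_x$ be the set of $\la u,\Sigma'\ra\in\xi$ for which there is no $w$ with $\la x,\la u,\Sigma',w\ra\ra\in\mathcal B$. In $V[G_\xi]$, define
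$$W=\{x<\mu_\xi:\text{I has a winning strategy in }\cG(\cR_x)\}.$$

\medskip\noindent\textbf{Step 1:} \emph{$t$ forces that $W$ is non-null.}

Let $G\ni t$ be generic. Since $W\in K_e^-[G_\xi]$, it suffices by (C2) to show that $x_e\in W$. We apply Lemma \ref{lem:game}(1) with $K=K^+_e$, $M=M_e^+$ and $r_0=t|\xi$. So let $r\in G_\xi$ extend $t|\xi$, and let $\Sigma'\in M$ cover its $M$-high events. We must show that $\la r|M,\Sigma'\ra\in\cR_{x_e}$. By the elementarity of $K_e^+$, it is enough to take a guard $w\in M$ which can be added to $r|M$, and to show that $T$ absorbs $\rho'=\rho[x_e,r|M,\Sigma',w]$.

The condition $t\cup r$ is marked at $M$ and has trace $r|M$ there. By Lemma \ref{lem:trace}, and since walls are irrelevant to (S4),
$$t'=t\cup r\cup r|M\cup\{w\}$$
is a condition. It lies in $T$. Let $(X',\Lambda\cup M,\de^++1)$ be the frame from Lemma \ref{lem:frame}(3), so that $\rho'\in X'$. We check (a) and (b) for $t'$ and $\rho'$.

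The node $M$ is a witness for $w$. Let $M_0$ be a witness for a member of $\Gamma$. The records of $r$ concern only members of $\xi$, and $M_0\cap\xi\seq M$ by Lemma \ref{lem:frame}(1). So on $M_0\times\de_{M_0}$ they are the records of $r|M$, and $M_0$ remains a witness. This gives (a).

Let $\eta\in\Lambda\cup M$. If $\eta\in\xi$, then $\eta\in M$. The digits at $\eta$ are then in $r|M$. Each event at $\eta$ is in $r|M$ or is $M$-high, and in the latter case it starts after $\de^+$ and is covered by $\Sigma'$. If $\eta\notin\xi$, then the entries at $\eta$ are those of $t$. By the choice of $e$ and Lemma \ref{lem:frame}(2), the only event at such a coordinate which starts in $[h,\de^+]$ is $e$, and $\la\xi,x_e\ra$ is listed in $\rho'$. This gives (b).

The weight has dropped, since $e$ no longer counts and all new events have coordinates in $\xi$. So $T$ absorbs $\rho'$ by induction.

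\medskip\noindent\textbf{Step 2:} \emph{For club many $N$, each opponent for $\rho$ at $N$ belongs to a generic $G$ for which $W$ is non-null.}

Let $T^*\in X$ be the set of members of $\ps_\zeta$ which force that $W$ is non-null. By Step 1 and Lemma \ref{lem:complete}(3), $t^\xi\in T^*$. Obtain $\rho^\xi$ from $\rho$ by deleting all entries, and all pairs of $v$ and $\Sigma$, whose coordinates are not in $\xi$. The hypotheses of the lemma hold for $T^*$, $t^\xi$ and $\rho^\xi$ with the original frame. Since $e\notin t^\xi$, induction shows that $T^*$ absorbs $\rho^\xi$. If $q$ is an opponent for $\rho$, then $q^\xi$ is an opponent for $\rho^\xi$. Now apply Lemma \ref{lem:complete}(3) to $q$.

\medskip\noindent\textbf{Step 3:} \emph{$T$ absorbs $\rho$.}

Let $X^*$ be any hull containing $\zeta,T,\rho,\xi$ and the club of Step 2. Let $q$ be an opponent for $\rho$ at $N=X^*\cap\zeta$, and take $G\ni q$ as in Step 2. Set $K=X^*\cap H$. The condition $q|\xi$ is marked at $K\cap\xi$, so $K[G_\xi]\cap V=K$.

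Choose $A,Z\in K[G_\xi]$ for $W$ as in Definition \ref{def:cla}(2). If $f$ is an $N$-high event of $q$ at $\xi$, then $K\cap D_\xi\seq K^-_f$ by (S1), so $x_f\notin Z$. Hence some $x\in A$ satisfies $x\mathrel{R}x_f$ for all such $f$. Note that $x\in K$. Let $r_0\in G_\xi$ extend $q|\xi$ and force these relations.

Since $x\in W$, Lemma \ref{lem:game}(2) gives $r\in G_\xi$ extending $r_0$, and a type $\Sigma'\in N\cap\xi$, such that $\la r|N,\Sigma'\ra\in\cR_x$ and the $(N\cap\xi)$-high events of $r$ face $\Sigma'$. Apply Lemma \ref{lem:seal} to $q\cup r$ with $Q=\xi$, obtaining a guard $w$. By the definition of $\cR_x$, $T$ absorbs $\rho'=\rho[x,r|N,\Sigma',w]$, and $\rho'\in N$. Choose a node $N_1\in N$ containing $\rho'$ from a club witnessing this, and let $q_1$ be given by Lemma \ref{lem:seal}.

Then $q_1$ is an opponent for $\rho'$ at $N_1$. Clauses (O1)--(O3) follow from Lemma \ref{lem:seal}, since $r\seq\xi$. Clause (O4) holds at coordinates in $\xi$ by the choice of $\Sigma'$, and elsewhere by (O4) for $q$ and the choice of $r_0$. So $q_1$, and with it $q$, is compatible with a member of $T\cap N_1\seq T\cap N$.
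\end{proof}

For open $T\seq\ps_\zeta$, let $\cL(\zeta,T)$ be the set of $\la u,\Sigma\ra\in\zeta$ such that $T$ absorbs $(u\cup\{w\},\{w\},\es,\Sigma)$ for every guard $w\in\zeta$ which can be added to $u$.

\begin{corollary}\label{cor:reflect}
Let $T\seq\ps_\zeta$ be open, let $X$ be a hull containing $\zeta$ and $T$, let $N=X\cap\zeta$, and let $\Sigma\in N$ be a type.
\begin{enumerate}
\item If $t\in T$ is marked at $N$ and its $N$-high events are covered by $\Sigma$, then $\la t|N,\Sigma\ra\in\cL(\zeta,T)$.
\item If $q\in\ps$ is marked at $N$, its $N$-high events face $\Sigma$, and $\la q|N,\Sigma\ra\in\cL(\zeta,T)$, then $q$ is compatible with a member of $T\cap N$.
\end{enumerate}
The same holds with any live $\xi\in\zeta$ in place of $\zeta$.
\end{corollary}
\begin{proof}
For (1), by elementarity we need only consider guards $w\in N$. Apply Lemma \ref{lem:reflect} to $t\cup t|N\cup\{w\}$ and the frame $(X,N,\de_N)$. For (2), apply Lemma \ref{lem:seal} with $Q=H$, choosing $N_1\in N$ from a club which witnesses absorption of the resulting root. The last sentence holds because Assumption \ref{ass} for $\zeta$ implies it for $\xi$.
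\end{proof}

\section{Separating Conditions}\label{sec:separate}

We cannot apply Corollary \ref{cor:reflect} with $t=q$, since a type which covers an event need not be faced by it. In this section we separate the two roles, one event at a time.

Fix $T$ and $X$ as in Proposition \ref{prop:generic}, and let $N=X\cap\zeta$. The letters $t$ and $q$ now denote members of $\ps_\zeta$ marked at $N$.

\subsection{Spines}

We define the \emph{spine} $e_1,e_2,\dots$ of $t$ by recursion. Set $M_0=\Lambda_0=N$ and $h_0=\de_N$. The \emph{$k$-future} of $t$ is the set of its events which have coordinate in $\Lambda_k$ and start at or after $h_k$. If the $k$-future is empty, the spine has length $k$. Otherwise $e_{k+1}$ is the member of the $k$-future which starts first. Writing $e_i=\la\xi_i,\de^-_i,\de^+_i,x_i\ra$, we set
$$M_{k+1}=M^+_{e_{k+1}},\qquad\Lambda_{k+1}=\Lambda_k\cup M_{k+1},\qquad h_{k+1}=\de^+_{k+1}+1.$$
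Lemma \ref{lem:frame} gives frames $(X_k,\Lambda_k,h_k)$ with $X_0=X$, and shows that $e_{k+1}$ is uniquely determined. The \emph{$k$-past} of $t$ is
$$\pi_k(t)=\la t|N,d_1,\dots,d_k\ra,\quad\text{where}\quad d_i=\bigl\la\xi_i,\ \de^-_i,\ x_i,\ t|M_i,\ \la M_l\cap\xi_i:l<i\ra\bigr\ra.$$
Its weight is that of $\{e_1,\dots,e_k\}$. By Lemma \ref{lem:frame}(1), (S1) and (K), each $M_l\cap\xi_i$ with $l<i$ is an element of $M^-_{e_i}$. It follows that $\pi_k(t)\in X_k$.

The next lemma says that we can update the past after an extension inside the last memory, knowing only a trace of the extension.

\begin{lemma}\label{lem:update}
Let $k\geq1$, $e=e_k$, $\xi=\xi_k$ and $\vec m=\la M_l\cap\xi:l<k\ra$. Suppose that $t|\xi\seq r\in\ps_\xi$ and that $t'=t\cup r$ is a condition. Use primes for the spine of $t'$. Then $e=e'_{k'+1}$ for some $k'$, and:
\begin{enumerate}
\item The list $e'_1,\dots,e'_{k'}$ consists of the $e_i$ with $i<k$ and $\xi_i\notin\xi$, together with some events in $r|M^-_e$. So $\Lambda'_{k'}\setminus\xi=\Lambda_k\setminus\xi$, and $\pi_{k'}(t')$ has smaller weight than $\pi_k(t)$.
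\item Each event in the $k'$-future of $t'$ is $e$, or is an $M^-_e$-high event of $r$, or is in the $k$-future of $t$ and has coordinate outside $\xi$.
\item $\pi_{k'}(t')$ and $\Lambda'_{k'}\cap\xi$ are computed from $\pi_{k-1}(t)$, $\xi$, $\vec m$ and $u=r|M^-_e$ by a fixed definable procedure.
\end{enumerate}
\end{lemma}
\begin{proof}
Call an event \emph{outer} if its coordinate is not in $\xi$. The conditions $t$ and $t'$ have the same outer events. An event $f$ starting after $\de_N$ is on the spine exactly when two things hold. First, its coordinate lies in $N$, or in $M^+_{f'}$ for a spine event $f'$ which ends before $f$ starts. Second, $f$ does not start in the interval of an earlier spine event.

If $f$ is outer, only outer spine events matter for the first clause, since $M^+_{f'}\seq\xi$ for the others. Given the first clause, only outer spine events matter for the second, by Lemma \ref{lem:frame}(2). So by induction on starting times, the two spines have the same outer events. One of them is $e$.

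Lemma \ref{lem:frame}(1), applied to $t'$, gives $\Lambda'_{k'}\cap\xi\seq M^-_e$. This implies (1). It also implies (2), using Lemma \ref{lem:frame}(2) for the outer events.

For (3), run the recursion which defines the spine on the events of $u$ together with the outer events among $e_1,\dots,e_{k-1}$. The latter are known to be on the spine. Their intervals are known, since $\de^+_l$ is the height of $M_l\cap\xi$, and likewise $\de_N$ is the height of $M_0\cap\xi$. So we only need to keep track of the sets $\Lambda'_i\cap\xi$. We get these from $\vec m$ and from the sets $M^+_f$ for $f\in u$, which can be read off the nodes of $u$.

It remains to compute the terms of the new past. For $l=0$ and for outer $e_l$ we have $t'|M_l=t|M_l\cup u|(M_l\cap\xi)$. For $f\in u$ we have $t'|M^+_f=u|M^+_f$. The required intersections are in $\pi_{k-1}(t)$ already, or have the form $M^+_f\cap\eta$, or have the form $(M_l\cap\xi)\cap\eta$ with $\eta\in\xi$.
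\end{proof}

\subsection{Good Pairs}

We define when a pair $\la\pi,\Sigma\ra$ is \emph{good}, where $\Sigma$ is a type and $\pi$ is a sequence with the form of a past. The definition is by recursion on the weight of $\pi$, and its only parameters are $\cH$, $\zeta$ and $T$.

If $\pi=\la u\ra$, the pair is good when $\la u,\Sigma\ra\in\cL(\zeta,T)$.

Suppose instead that $\pi$ consists of $\bar\pi$ followed by $\la\xi,\de^-,x,u^*,\vec m\ra$. For $n<\om$, let $\cR_n$ be the set of $\la u,\Sigma'\ra\in\xi$ with the following property. The procedure of Lemma \ref{lem:update}, applied to $\bar\pi,\xi,\vec m,u$, returns a sequence $\pi'$ of smaller weight than $\pi$ and a set $\Lambda'$, and
\begin{equation}\label{eq:next}
\bigl\la\pi',\ (\Sigma\setminus\xi)\cup\{\la\xi,n\ra\}\cup(\Sigma'\cap(\Lambda'\times\om))\bigr\ra
\end{equation}
is good. In $V[G_\xi]$, let $\cT$ consist of the sets $U^\xi_n$ for which I has a winning strategy in $\cG(\cR_n)$. Let $T^*$ be the set of members of $\ps_\xi$ which force:
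\begin{enumerate}
\item[$(\dagger)$] $\cT$ contains a neighborhood base at $x$, and $x$ faces $U^\xi_n$ whenever $\la\xi,n\ra\in\Sigma$.
\end{enumerate}
We declare $\la\pi,\Sigma\ra$ good when $\la u^*,\Sigma\cap\xi\ra\in\cL(\xi,T^*)$.

Suppose that $\pi=\pi_k(t)$ with $k\geq1$, that $e=e_k$, and that $\Sigma\seq\Lambda_k\times\om$. We need two remarks about definability.

First, $\bar\pi$, $\xi$ and $\Sigma\setminus\xi$ are in $X_{k-1}$. So the relation ``$\la u,\Sigma'\ra\in\cR_n$'', in the variables $\vec m,n,u,\Sigma'$, is a subset of $\xi$ which lies in $X_{k-1}$, and hence in $K^-_e$. Since $\vec m\in K^-_e$, we get $\la\cR_n:n<\om\ra\in K^-_e$ and $\cT\in K_e^-[G_\xi]$.

Second, $T^*\in X_k$ and $X_k\cap\xi=M_k$. So Corollary \ref{cor:reflect} applies to $\xi$, $T^*$, the node $M_k$ and the type $\Sigma\cap\xi\in M_k$. All $M_k$-high events of $t|\xi$ belong to the $k$-future of $t$.

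\begin{lemma}\label{lem:good1}
Let $t\in T$ and let $\Sigma\seq\Lambda_k\times\om$ be a type. Suppose that the $k$-future of $t$ is covered by $\Sigma$ and that $e_1,\dots,e_k$ face $\Sigma$. Then $\la\pi_k(t),\Sigma\ra$ is good.
\end{lemma}
\begin{proof}
We use induction on the weight of $\pi_k(t)$. For $k=0$ this is Corollary \ref{cor:reflect}(1). Let $k\geq1$, and use the notation above.

We claim that $t$ forces $(\dagger)$. Its second half holds by hypothesis. For the first, let $G\ni t$ be generic. Every small enough basic neighborhood $U^\xi_n$ of $x$ is faced by the points of all earlier events of $t$ at $\xi$. We show that any such $U_n^\xi$ is in $\cT$.

Let $r_0\in G_\xi$ extend $t|\xi$ and force these properties of $U^\xi_n$. Let $r$ and $\Sigma'$ be as in the hypothesis of Lemma \ref{lem:game}(1), for $K=K^-_e$. By Lemma \ref{lem:update}, the condition $t'=t\cup r\in T$, the index $k'$ and the type in \eqref{eq:next} satisfy the hypotheses of the present lemma, with smaller weight. So $\la r|M^-_e,\Sigma'\ra\in\cR_n$. By Lemma \ref{lem:game}(1), $U^\xi_n\in\cT$. This proves the claim.

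Let $\bar t$ be a reduction of $t$ to $\ps_\xi$ as in Lemma \ref{lem:complete}(4), with $\bar t|M_k=t|M_k$. Then $\bar t\in T^*$, it is marked at $M_k$, and its $M_k$-high events are covered by $\Sigma\cap\xi$. By Corollary \ref{cor:reflect}(1), $\la t|M_k,\Sigma\cap\xi\ra\in\cL(\xi,T^*)$.
\end{proof}

\begin{lemma}\label{lem:good2}
Consider the spine of $q$, and let $\Sigma\seq\Lambda_k\times\om$ be a type. Suppose that the $k$-future of $q$ faces $\Sigma$ and that $\la\pi_k(q),\Sigma\ra$ is good. Then $q$ is compatible with a member of $T\cap N$.
\end{lemma}
\begin{proof}
We use induction on the weight of $\pi_k(q)$. For $k=0$ this is Corollary \ref{cor:reflect}(2). Let $k\geq1$, and use the notation above for $q$.

By Corollary \ref{cor:reflect}(2) at $M_k$, the condition $q\cup q|\xi$ is compatible with a member of $T^*$. So there is a generic $G\ni q$ for which $(\dagger)$ holds. Let $O$ be a basic neighborhood of $x$ which is faced by the points of all later events of $q$ at $\xi$. The family $\{U\in\cT:U\seq O\}$ belongs to $K^-_e[G_\xi]$ and contains a neighborhood base at $x$. By Lemma \ref{lem:null}(2) and (C2), $x$ faces some member $U^\xi_n$ of this family.

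Choose $r_0\in G_\xi$ extending $q|\xi$ so that, in $q\cup r_0$, the event $e$ and all later events at $\xi$ face $\Sigma\cup\{\la\xi,n\ra\}$. Since $U^\xi_n\in\cT$, we may take the index $n$ so that I has a winning strategy in $\cG(\cR_n)$. Lemma \ref{lem:game}(2), for $K=K_e^-$, gives $r\in G_\xi$ extending $r_0$ and a type $\Sigma'$, faced by the $M_e^-$-high events of $r$, such that $\la r|M^-_e,\Sigma'\ra\in\cR_n$.

By Lemma \ref{lem:update} and the definition of $\cR_n$, the condition $q\cup r$, the index $k'$ and the type in \eqref{eq:next} satisfy the hypotheses of the present lemma, with smaller weight. So $q\cup r$ is compatible with a member of $T\cap N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:generic}]
Extending $q$, we may assume that $q\in T$. Let $k$ be the length of its spine, so that the $k$-future is empty. By Lemma \ref{lem:good1}, $\la\pi_k(q),\es\ra$ is good. By Lemma \ref{lem:good2}, $q$ is compatible with a member of $T\cap N$.
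\end{proof}

\section{Putting It Together}\label{sec:final}

\begin{lemma}\label{lem:cardinals}
$\ps$ preserves $\om_1$ and all cardinals from $\ka$ on, and it forces $\ka=\aleph_2$.
\end{lemma}
\begin{proof}
For stationarily many hulls $X$, the set $N=X\cap H$ is a node. Each condition in $N$ extends to one marked at $N$, which is $(X,\ps)$-generic by Proposition \ref{prop:generic}. So $\om_1$ is preserved. Lemma \ref{lem:cc} takes care of the cardinals from $\ka$ on.

Let $\alpha<\ka$. By density, $\alpha$ is covered by the sets $K\cap\alpha$, for nodes $K\in\bigcup G$ with $\alpha\in K$. By (S1), each of these sets is determined by $\de_K$. So $|\alpha|\leq\aleph_1$ in $V[G]$.
\end{proof}

\begin{lemma}\label{lem:density}
Let $G\seq\ps$ be generic and $\xi$ live.
\begin{enumerate}
\item The points of the events at $\xi$ in $\bigcup G$, in order of starting time, form a solution to the clique problem named at $\xi$.
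\item The set $a_\xi$ of $n$ such that the digit $\la\xi,n\ra$ is in $\bigcup G$ is infinite and almost contained in each member of $\mathcal F_\xi$.
\item $a_\xi\neq a_\eta$ for each live $\eta\neq\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $e$ precedes $f$ at $\xi$, then $x_e\in K^-_f$ by (S1). So $x_e\neq x_f$ by (C2), and $x_e\lhd x_f$ by (C3). It remains to extend a given $p$ by an event at $\xi$ which starts after a given time $\ga$.

Take a node $K^-$ containing $p,\ga,\xi,\ps_\xi$. Add it and its marker from (C2) to $p$, obtaining $p'$. Pass to a generic $G'\ni p'$. Let $f_1,\dots,f_m$ be the events of $p$ at $\xi$, in order, and set
$$P_i=\{y:x_{f_l}\lhd y\text{ for all }l\leq i\}.$$
Then $P_m$ is non-null. This is clear if $m=0$. Otherwise $x_{f_m}\in P_{m-1}\in K^-_{f_m}[G'_\xi]$, and Lemma \ref{lem:null}(1) applies.

Choose $x\in P_m$ outside all null sets in $K^-[G'_\xi]$, and let $r\in G'_\xi$ extend $p'|\xi$ and force this. Take a node $K^+$ containing $p'\cup r$ and $x$. Add to $p'\cup r$ the node $K^+$, its marker from (C2), the block $\la\xi,\de_{K^-},\de_{K^+}\ra$ and the event with point $x$. The result is a condition. Indeed, $\xi$ was already active at $\de_{K^-}$, only members of $\xi\cup\{\xi\}$ are active during the new block, and no other block or wall reaches $\de_{K^+}$.

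(2) Any pledge can be added, with $m$ above the existing digits. Given finitely many pledges, we can extend inside $\ps_\xi$ to certify that some large $n$ belongs to all of their sets, and then add the digit $\la\xi,n\ra$.

(3) By symmetry assume $\xi\notin\eta$. As in (2), add a digit $\la\eta,n\ra$ with $n$ above the existing digits at $\xi$. This adds no entry at $\xi$. Then add a pledge at $\xi$ with $m=n$ and the set $\om\setminus\{n\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We force over $V=V_0[g]$ with $\ps$. Cardinals behave as claimed, by Lemma \ref{lem:cardinals}.

Let $\tau$ be a $\ps$-name for a clique problem on an ordinal $\mu$, with an enumerated base, together with a proper filter $\mathcal F$ on $\om$ generated by the cofinite sets and $\aleph_1$ further sets. We show that $\ps$ forces the problem to have a solution and $\mathcal F$ to have an infinite pseudo-intersection. This yields $\cla$ and $\mathfrak p>\aleph_1$, since a name for such data below a condition can be mixed with a trivial example.

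Take $j:V\to V^*$ as in Lemma \ref{lem:old}(3), for a large $\theta$, with $j(\ell)(\ka)=\la\mu,\tau\ra$. Let $\xi=j[H]$. By Lemma \ref{lem:regular}, $\xi$ is regular in $V^*$, and its transitive collapse maps $j(\ps)\cap\xi$ onto $\ps$. So $\xi$ is live in $V^*$, and the data named at $\xi$ are the copy of $\tau$.

Given $p\in\ps$, let $G^*\ni j(p)$ be $j(\ps)$-generic over $V$. Then $G=j^{-1}[G^*]$ is $\ps$-generic and contains $p$, and $j$ extends to an elementary embedding of $V[G]$ into $V^*[G^*]$. By Lemma \ref{lem:density}, applied in $V^*$, the model $V^*[G^*]$ contains an $\om_1$-sequence $\la x_\alpha\ra$ of distinct points which is $\lhd$-increasing for the problem $\tau[G]$, in the sense that $x_\alpha\lhd x_\beta$ whenever $\alpha<\beta$. It also contains an infinite pseudo-intersection of $\mathcal F$.

Since $j\restriction\mu\in V^*$, the sequence $\la j(x_\alpha)\ra$ is in $V^*[G^*]$, and it solves the image of the problem under $j$. The filter $j(\mathcal F)$ has the same generators as $\mathcal F$. By elementarity, $V[G]$ contains a solution and a pseudo-intersection. As $p$ was arbitrary, $\ps$ forces $\cla$ and $\mathfrak p>\aleph_1$. Since $\oca$ implies $\mathfrak b=\aleph_2$, we get $\mathfrak p=\aleph_2$.

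Finally, $\ps$ has size $\lambda$ and is $\ka$-c.c., so it forces $2^{\aleph_1}\leq\lambda^{<\ka}=\lambda$. For each $y\in H$, the live memory $j[H]$ of $V^*$ contains $j(y)$, so $y$ belongs to a live memory of $V$. Hence there are $\lambda$ live memories, and $2^{\aleph_0}\geq\lambda$ by Lemma \ref{lem:density}(3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
A supercompact cardinal $\ka$ is consistent with the Generalized Continuum Hypothesis if it is consistent at all. Under that hypothesis, Theorem \ref{thm:main} applies to every regular $\lambda>\ka$, and $\lambda=\ka^+$ gives $2^{\aleph_0}=\aleph_3$. Now use Proposition \ref{prop:implies}.
\end{proof}

\end{document}
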